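\documentclass{amsart}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem*{conjecture}{Conjecture}
\theoremstyle{definition}
\newtheorem*{notation}{Notation}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem*{remarks}{Remarks}
\numberwithin{equation}{section}

\newcommand{\ket}[1]{\vert #1\rangle}
\newcommand{\G}{\mathcal G}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{Two-Qubit Gates and the Solovay--Kitaev Exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that on four or more qubits, every finite, inverse-closed,
universal set of two-qubit gates has Solovay--Kitaev exponent one.
The circuits are found in polynomial time, and they use neither
ancillas nor measurements.
\end{abstract}
\maketitle

\setcounter{section}{-1}

\section{Introduction}\label{intro}

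The Solovay--Kitaev theorem approximates a unitary operator to
accuracy $\epsilon$ by $O(\log^{\alpha}(1/\epsilon))$ gates from a
universal set. Counting forces $\alpha\ge1$, and it is a
long-standing problem whether $\alpha$ can be brought down to $1$
without arithmetic assumptions on the gates. Our aim is to settle
this for two-qubit gates acting on four or more qubits (Theorem
\ref{main}), by means of an exact identity in $U(16)$ (Theorem
\ref{identity}).

Let $K=\mathbb C^2\otimes\mathbb C^2$. A unit vector $\phi\in K$,
viewed as a $2\times2$ matrix, has singular values $c\ge s\ge0$, and
we set $\kappa(\phi)=c^2-s^2$. Let $R_\phi=1-2\phi\phi^*$ be the
corresponding reflection. For example, if
$\phi_0=(\ket{01}-\ket{10})/\sqrt2$, then $R_{\phi_0}$ interchanges
the two qubits. We number the qubits of $K\otimes K$ from $1$ to $4$,
and write $(ij)$ for the operator interchanging qubits $i$ and $j$.

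\begin{theorem}\label{identity} Let $\phi\in K$ be a unit vector. On
$K\otimes K$ set
$$Q=R_\phi\otimes1,\qquad A=(13),\qquad B=(24),\qquad S=AB,\qquad
\rho=SQ,$$
and for $k\ge0$ define
\begin{gather*}
W_0=(AQA)(QSQ)(BQB)(QSQ),\qquad W_{k+1}=W_k^{-1}\rho\, W_k,\\
Y_k=(\rho^2\,W_k^{-1}\rho^2\,W_k)^2.
\end{gather*}
Then $Y_k$ is unitarily conjugate to
$e^{i\theta}I_3\oplus e^{-i\theta}I_3\oplus I_{10}$, where
$$\theta=4\arcsin\left(\vert 2\kappa(\phi)^4-1\vert^{2^k}\right).$$
\end{theorem}

\begin{remark} The word $Y_k$ has length $O(2^k)$. Thus for
$0<\kappa(\phi)<1$ its distance from the identity is exponentially
small in its length, and this distance is known exactly.
\end{remark}

By a gate set we mean a finite set $\G\subset U(4)$ which is closed
under inverses. One-qubit gates $g$ are included as $g\otimes1$. A
$\G$-circuit of length $\ell$ on $q$ qubits is a product of $\ell$
elements of $\G$, each applied to some ordered pair of distinct
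qubits. We say that $\G$ is universal if the $\G$-circuits on two
qubits are dense in $PU(4)$.

\begin{theorem}\label{main} For each universal gate set $\G$ there is
a constant $C$ with the following properties.

(a) For $U\in U(16)$ and $N\ge2$, there is a $\G$-circuit $X$ on four
qubits with $\dist(U,X)\le e^{-N}$, of length at most
$$C\,N\exp(7\sqrt{\log N})=N^{1+o(1)}.$$

(b) Let $U$ be a product of $M$ arbitrary two-qubit unitaries on
$q\ge4$ qubits, let $0<\epsilon\le e^{-2}$, and set
$N=\log(M/\epsilon)$. There is a $\G$-circuit $X$ on the same $q$
qubits with $\dist(U,X)\le\epsilon$, of length at most
$CMN\exp(7\sqrt{\log N})$.

(c) Given access to the binary digits of the matrices involved, these
circuits can be computed deterministically, in time polynomial in $N$
(and in $M$ and $q$, for (b)).
\end{theorem}

\begin{remarks} (a) The exponent $1$ is optimal (Proposition
\ref{lower}). The entries of the gates can be arbitrary complex
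numbers. We do not assume that CNOT, SWAP, or any other nontrivial
gate of finite order can be realized exactly.

(b) For general gate sets, Dawson and Nielsen \cite{DN} obtain the
exponent $3.97$, and Kitaev, Shen and Vyalyi \cite{KSV} any exponent
above $3$. Kuperberg \cite{Ku} lowered this threshold to $1.4404..$,
in every dimension. To my knowledge this was the best bound for a
general $\G$, even for the mere existence of the circuits. For a
single qubit Yehuda \cite{Y} has reached $1.1374..$.

(c) If the gates have algebraic entries, then circuits of length
$O(N)$ exist, by the spectral gap theorem of Bourgain and Gamburd
\cite{BG} and an argument of Harrow, Recht and Chuang \cite{HRC}. That
proof does not give an efficient algorithm, so part (c) appears to be
new for general algebraic gates as well. Efficient algorithms with
length $O(N)$ are known for special arithmetic sets such as
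Clifford$+T$ \cite{RS}.
\end{remarks}

Section \ref{circuits} collects some standard facts about circuits.
Theorem \ref{identity} is proved in Section \ref{identityproof}. In
three dimensions, with $\rho$ a quarter turn, the recursion
$W\to W^{-1}\rho W$ is the recursive expansion of composite pulses due
to Levitt and Ernst \cite{LE}. It needs an exact quarter turn, which a
general gate set does not provide. The new point is that a
quarter turn can be made from an arbitrary two-qubit gate and
relabelings of the qubits, and that for our choice of $W_0$ the whole
problem in $U(16)$ splits into three dimensional ones. Exact
symmetries of order two are used for a related purpose in \cite{Y}.

Theorem \ref{main} is deduced in Section \ref{mainproof}, by
Kuperberg's method of aiming short steps with conjugations. Section
\ref{questions} lists what we have not proved.

\begin{notation} The operator norm is denoted by $\Vert\cdot\Vert$, and
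$\dist(U,X)=\min_{\vert\lambda\vert=1}\Vert U-\lambda X\Vert$.
Logarithms are natural. We use $R_x=1-2xx^*$ for a unit vector $x$ in
any Hilbert space. For $x,y\in K$ we abbreviate $x\otimes y$ to $xy$.
\end{notation}

\section{Circuits and permutations}\label{circuits}

Since $\dist$ ignores phases, we can replace $\G$ by the set of all
scalar multiples of its elements which lie in $SU(4)$. This set is
again finite and closed under inverses. From now on we assume that
$\G\subset SU(4)$ is universal.

The closure of the group of circuits on two qubits is a subgroup of
$SU(4)$ which maps onto $PU(4)$, so it equals $SU(4)$. Every unitary
operator on four qubits is a product of two-qubit unitaries \cite{Ba}.
Hence, for the same reason, the circuits on four qubits are dense in
$SU(16)$. The classical Solovay--Kitaev theorem therefore applies in
both groups. We need only the following form of it (\cite{DN}, or
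Theorem 8.5 of \cite{KSV}).

\begin{theorem}\label{SK} Fix a finite inverse-closed subset of
$SU(d)$ which generates a dense subgroup. For $U\in SU(d)$ and
$0<\delta\le1/2$, a word $X$ in this set with
$\Vert U-X\Vert\le\delta$, of length $O(\log^4(1/\delta))$, can be
computed in time polynomial in $\log(1/\delta)$.
\end{theorem}

Permutations of the qubits are not among our gates. The next lemma
explains why we can use them nevertheless.

\begin{lemma}\label{relabel} Consider a product of $\ell$ gates and
any number of permutations of the qubits. If the permutations alone,
in the given order, have product $1$, then the whole product is equal
to a $\G$-circuit of length $\ell$.
\end{lemma}

\begin{proof} Write $g_{ij}$ for the gate $g$ applied to the pair
$(i,j)$. For a permutation $\pi$ we have
$\pi g_{ij}=g_{\pi(i)\pi(j)}\pi$. Use this to move all of the
permutations to the right, where they cancel.
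\end{proof}

We also recall the usual lower bound (see \cite{HRC}).

\begin{proposition}\label{lower} If every $U\in U(16)$ is within
distance $e^{-N}$ of a $\G$-circuit of length at most $\ell$, then
$\ell\ge c_0N-O(1)$, where $c_0>0$ depends only on $\G$.
\end{proposition}

\begin{proof} There are at most $(12\vert\G\vert+1)^\ell$ such
circuits, and a ball of radius $e^{-N}$ in $PU(16)$ has Haar measure
$O(e^{-255N})$.
\end{proof}

\section{Proof of Theorem \ref{identity}}\label{identityproof}

We begin with the three dimensional calculation, which is essentially
that of \cite{LE}.

\begin{lemma}\label{squaring} Let $E$ be a real Euclidean space of
dimension three, and let $f\in E$ be a unit vector. Suppose that
$\rho\in O(E)$ satisfies $\rho f=-f$ and rotates $f^\perp$ through a
right angle. Let $W_0\in O(E)$, set $t=\langle f,W_0f\rangle$, and
define $W_k$ and $Y_k$ by the recursion in Theorem \ref{identity}.
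Then $Y_k$ is a rotation through the angle
$\pm4\arcsin(\vert t\vert^{2^k})$.
\end{lemma}

\begin{proof} For every $x\in E$ we have
$\langle x,\rho x\rangle=-\langle f,x\rangle^2$. Hence the numbers
$t_k=\langle f,W_kf\rangle$ satisfy
$$t_{k+1}=\langle W_kf,\rho W_kf\rangle=-t_k^2,$$
and $\vert t_k\vert=\vert t\vert^{2^k}$. The operators $\rho^2$ and
$W_k^{-1}\rho^2W_k$ are the half turns about $f$ and $W_k^{-1}f$. Their
axes meet at the angle $\arccos\vert t_k\vert$, so their product is a
rotation through twice this angle. Thus $Y_k$ is a rotation through
$4\arccos\vert t_k\vert=2\pi-4\arcsin\vert t_k\vert$.
\end{proof}

We now return to $K\otimes K$. By the singular value decomposition,
$\phi=(g\otimes g')(c\ket{00}+s\ket{11})$ for some $g,g'\in U(2)$. The
operator $g\otimes g'\otimes g\otimes g'$ commutes with $A$ and $B$.
After conjugating by it, we can assume that
$$\phi=c\ket{00}+s\ket{11}.$$
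Set
$$\psi=-s\ket{00}+c\ket{11},\qquad \kappa=c^2-s^2,\qquad \sigma=2cs,$$
so that $\kappa^2+\sigma^2=1$. Note that $S=AB=BA$ interchanges the two
copies of $K$. The permutation $F=(12)(34)$ satisfies
\begin{equation}\label{flip}FQF=Q,\qquad FAF=B.\end{equation}

Let $\mathcal H_j$ be the span of the basis vectors
$\ket{x_1x_2x_3x_4}$ for which $x_1-x_2+x_3-x_4=j$. These subspaces are
mutually orthogonal, and each is invariant under $A$, $B$ and $Q$.

\begin{proposition}\label{blocks} For $j=-1,0,1$, the space
$\mathcal H_j$ contains three orthonormal vectors whose real span
$E_j$ is invariant under $\rho$ and $W_0$. The restrictions of $\rho$
and $W_0$ to $E_j$ satisfy the hypotheses of Lemma \ref{squaring},
with $t=2\kappa^4-1$ in all three cases.
\end{proposition}

\begin{proof} First suppose that $j=1$. Write $p=\ket{10}$, and let
$E_1$ be the real span of
$$f=\frac{p\psi-\psi p}{\sqrt2},\qquad
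\xi=\frac{p\phi-\phi p}{\sqrt2},\qquad
\eta=\frac{p\phi+\phi p}{\sqrt2}.$$
The operator $Q$ fixes $f$ and interchanges $\xi$ and $\eta$. The
operator $S$ fixes $\eta$ and changes the signs of $f$ and $\xi$.
Therefore
$$\rho f=-f,\qquad \rho\xi=\eta,\qquad \rho\eta=-\xi,$$
as required, and $T:=QSQ$ satisfies
$$Tf=-f,\qquad T\xi=\xi,\qquad T\eta=-\eta.$$

To find the action of $A$ and $B$, write $f=-s\alpha+c\beta$ and
$\xi=c\alpha+s\beta$, where
$$\alpha=\frac{\ket{1000}-\ket{0010}}{\sqrt2},\qquad
\beta=\frac{\ket{1011}-\ket{1110}}{\sqrt2}.$$
We have $A\alpha=-\alpha$, $A\beta=\beta$, $B\alpha=\alpha$ and
$B\beta=-\beta$, and both $A$ and $B$ fix $\eta$. Thus $E_1$ is
invariant under $A$, $B$ and $Q$, and
$$Af=-Bf=\kappa f+\sigma\xi.$$
It follows that
$$AQAf=\kappa^2f+\kappa\sigma\xi+\sigma\eta,\qquad
BQBf=\kappa^2f+\kappa\sigma\xi-\sigma\eta.$$
Since $W_0=(AQA)T(BQB)T$ and $AQA$ is self-adjoint,
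\begin{equation}\label{tplus}
\langle f,W_0f\rangle=-\langle AQAf,\,T\,BQBf\rangle
=\kappa^4-\kappa^2\sigma^2-\sigma^2=2\kappa^4-1.
\end{equation}

For $j=-1$ we use the vectors $Ff$, $F\xi$, $F\eta$. By (\ref{flip})
the same formulas hold for them with $A$ and $B$ interchanged. The
second expression in (\ref{tplus}) is unaffected by this interchange,
because $T$ is self-adjoint.

Now suppose that $j=0$. The space $\mathcal H_0$ has the orthonormal
basis
$$a_\pm=\frac{\ket{0000}\pm\ket{1111}}{\sqrt2},\quad
b_\pm=\frac{\ket{0011}\pm\ket{1100}}{\sqrt2},\quad
r_\pm=\frac{\ket{1001}\pm\ket{0110}}{\sqrt2}.$$
The permutation $F$ changes the sign of $r_-$ and fixes the other five
vectors. So on $\mathcal H_0$ it is the reflection $R_{r_-}$. Define
the unit vectors
$$v=QA\,r_-,\qquad u=AQA\,v=AQAQA\,r_-.$$
In the definition of $W_0$, write the first $S$ as $AB$ and the second
as $BA$. Using (\ref{flip}), we obtain
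\begin{align*}
W_0&=(AQAQA)(BQBQBQB)(AQ)\\
&=(AQAQA)\,F\,(AQAQA)\cdot(QA)\,F\,(AQ).
\end{align*}
Hence
\begin{equation}\label{tworeflections}
W_0=R_uR_v\quad\text{on }\mathcal H_0.
\end{equation}

It remains to calculate $u$ and $v$. We have
$$Aa_\pm=a_\pm,\qquad Ab_\pm=r_\pm,\qquad Ar_\pm=b_\pm,\qquad
Qr_\pm=r_\pm.$$
Expanding the tensor products gives
\begin{gather*}
\frac{\phi\phi+\psi\psi}{\sqrt2}=a_+,\qquad
z:=\frac{\phi\phi-\psi\psi}{\sqrt2}=\kappa a_-+\sigma b_+,\\
\frac{\phi\psi-\psi\phi}{\sqrt2}=b_-,\qquad
v=Qb_-=-\frac{\phi\psi+\psi\phi}{\sqrt2}=\sigma a_--\kappa b_+.
\end{gather*}
Consequently $a_-=\kappa z+\sigma v$ and $b_+=\sigma z-\kappa v$, while
$Qz=-a_+$ and $Qv=b_-$. We find successively
\begin{align*}
Av&=\sigma a_--\kappa r_+,\\
QAv&=-\sigma\kappa a_++\sigma^2b_--\kappa r_+,\\
u=AQAv&=-\sigma\kappa a_++\sigma^2r_--\kappa b_+ .
\end{align*}
Substituting for $b_+$, and using $a_++z=\sqrt2\,\phi\phi$, we get
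\begin{equation}\label{uformula}
u=\kappa^2v+\left(\sigma^2r_--\sqrt2\,\sigma\kappa\,\phi\phi\right).
\end{equation}

The vectors $v$, $b_-$, $r_-$, $\phi\phi$ are orthonormal, and
$$\rho b_-=v,\qquad \rho v=-b_-,\qquad \rho r_-=-r_-,\qquad
\rho(\phi\phi)=-\phi\phi.$$
By (\ref{uformula}) there is a unit vector $f_0$ in the real span of
$r_-$ and $\phi\phi$ such that
$$u=\kappa^2v+\sqrt{1-\kappa^4}\,f_0.$$
Let $E_0$ be the real span of $f_0$, $v$ and $b_-$. Then
$\rho f_0=-f_0$, and $\rho$ is a quarter turn in the plane of $v$ and
$b_-$. Since $u,v\in E_0$, (\ref{tworeflections}) shows that $E_0$ is
invariant under $W_0$. Finally $R_vf_0=f_0$, and so
$$\langle f_0,W_0f_0\rangle=1-2\langle u,f_0\rangle^2=2\kappa^4-1.
\qedhere$$
\end{proof}

\begin{remark} The essential cancellation is the absence of a term
$\psi\psi$ in (\ref{uformula}). This vector is fixed by $\rho$, and
with such a term the block would in general be four dimensional.
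\end{remark}

\begin{proof}[Proof of Theorem \ref{identity}] Let $\mathcal E$ be the
complex span of $E_{-1}$, $E_0$ and $E_1$. By Proposition \ref{blocks}
and Lemma \ref{squaring}, the restriction of $Y_k$ to $\mathcal E$ is
conjugate to $e^{i\theta}I_3\oplus e^{-i\theta}I_3\oplus I_3$.

The seven dimensional space $\mathcal E^\perp$ is also invariant under
the unitary operators $\rho$ and $W_0$, hence under every $W_k$. The
$(-1)$-eigenspace of the involution $\rho^2=R_\phi\otimes R_\phi$ has
dimension six, and each $E_j$ accounts for two of these dimensions.
Therefore $\rho^2=1$ on $\mathcal E^\perp$, and so $Y_k=1$ there.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{mainproof}

Let $\mathcal O\subset su(16)$ be the conjugacy class of
$iI_3\oplus(-iI_3)\oplus0_{10}$. We first turn the words $Y_k$ into
circuits at any prescribed distance from the identity, up to a bounded
factor. As in \cite{BSZ}, the distance is adjusted by substituting a
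coarsely compiled gate into the word.

\begin{proposition}\label{steps} There is a constant $C_1=C_1(\G)$ such
that for every real $m\ge2$ there is a $\G$-circuit $Y$ on four qubits,
of length at most $C_1m\log^4m$, with
$$Y=\exp(\theta H),\qquad H\in\mathcal O,\qquad
3e^{-m}\le\theta\le9e^{-m}.$$
\end{proposition}

\begin{proof} Let $V$ be a circuit of length $\ell$ on two qubits, and
apply Theorem \ref{identity} with $\phi=V\phi_0$. Then
$$Q=V_{12}\,(12)\,V_{12}^{-1},$$
so $Y_k$ is a product of gates and permutations. The letter $Q$ occurs
$7\cdot2^k-1$ times in $W_k$, and $28\cdot2^k+4\le2^{k+5}$ times in
$Y_k$.

If we delete the gates, then $\rho^2$ becomes $(12)(34)$. This lies in
the normal Klein four-subgroup of the symmetric group on four letters.
Hence $\rho^2W_k^{-1}\rho^2W_k$ also becomes an element of this
subgroup, and its square $Y_k$ becomes $1$. By Lemma \ref{relabel},
$Y_k$ is a $\G$-circuit of length at most $2^{k+6}\ell$.

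We now choose $k$ and $V$. Let $2^k\le m<2^{k+1}$, and put
$\tau=\exp(-m/2^k)$, so that $e^{-2}<\tau\le e^{-1}$. Choose
$V_*\in SU(4)$ with $2\kappa(V_*\phi_0)^4-1=\tau$. By Theorem \ref{SK}
there is a circuit $V$ with
$$\Vert V-V_*\Vert\le\frac1{1000m},\qquad \ell=O(\log^4m).$$
The largest singular value $c$ is a $1$-Lipschitz function of the unit
vector $\phi$, and $\kappa=2c^2-1$. Hence $2\kappa^4-1$ is
$32$-Lipschitz, and $t=2\kappa(V\phi_0)^4-1$ satisfies
$$\left\vert\frac t\tau-1\right\vert\le\frac{32e^2}{1000m}\le
\frac1{4m}.$$
Since $2^k\le m$ and $\tau^{2^k}=e^{-m}$, this gives
$\frac34e^{-m}\le t^{2^k}\le e^{1/4}e^{-m}$. The bounds for
$\theta=4\arcsin(t^{2^k})$ follow from $x\le\arcsin x\le\pi x/2$ on
$[0,1]$. We take $Y=Y_k$.
\end{proof}

The rest of the argument is an adaptation of the ``zigzag golf'' of
\cite{Ku}. We give the details in order to obtain the explicit bound.

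\begin{lemma}\label{thirty} Every $Z\in su(16)$ with
$\Vert Z\Vert\le1$ is a sum of $30$ elements of $\mathcal O$.
\end{lemma}

\begin{proof} Let $w_1,..,w_{16}$ be an orthonormal basis with
$Zw_j=i\mu_jw_j$. For $j\le15$ put $\nu_j=(1-\mu_j^2/4)^{1/2}$, and
define $H_j^\pm$ on the span of $w_j$ and $w_{16}$ by the matrix
$$i\left(\begin{matrix}\mu_j/2&\pm\nu_j\\ \pm\nu_j&-\mu_j/2
\end{matrix}\right),$$
which has eigenvalues $i$ and $-i$. On the other fourteen basis vectors
let $H_j^\pm$ be $\pm\,\mathrm{diag}(i,i,-i,-i,0,..,0)$. Then
$H_j^\pm\in\mathcal O$. Because $\sum_{j\le16}\mu_j=0$, we have
$Z=\sum_{j\le15}(H_j^++H_j^-)$.
\end{proof}

Let $L(N)$ be the least integer such that for every $U\in SU(16)$
there is a $\G$-circuit $X$ of length at most $L(N)$ with
$\Vert U-X\Vert\le e^{-N}$. This function is finite, by Theorem
\ref{SK}, and nondecreasing.

\begin{lemma}\label{correction} There is an absolute constant
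$n_0\ge2$ such that for $n_0\le n\le m$,
$$L(m+n/2)\le L(m)+60L(n)+30C_1m\log^4m.$$
\end{lemma}

\begin{proof} Given $U\in SU(16)$, choose a circuit $X$ of length at
most $L(m)$ with $\Vert U-X\Vert\le e^{-m}$. Write $UX^{-1}=\exp Z$,
where $Z$ is skew-Hermitian and $\Vert Z\Vert\le\frac\pi2e^{-m}$. The
trace of $Z$ lies in $2\pi i\mathbb Z$ and has absolute value at most
$8\pi e^{-2}<2\pi$. Hence $Z\in su(16)$.

Let $Y=\exp(\theta H)$ be as in Proposition \ref{steps}. Then
$\Vert Z/\theta\Vert\le1$, so by Lemma \ref{thirty} there are
$g_j\in SU(16)$ with
\begin{equation}\label{aim}
Z=\theta\sum_{j=1}^{30}g_jHg_j^{-1}.
\end{equation}
Choose circuits $X_j$ of length at most $L(n)$ with
$\Vert X_j-g_j\Vert\le e^{-n}$, and set
$$X'=\Bigl(\prod_{j=1}^{30}X_jYX_j^{-1}\Bigr)X.$$
The length of $X'$ satisfies the stated bound. With absolute implied
constants,
$$X_jYX_j^{-1}=\exp(\theta X_jHX_j^{-1})
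=1+\theta g_jHg_j^{-1}+O(\theta e^{-n}+\theta^2).$$
Since $\theta\le9e^{-m}$ and $n\le m$, (\ref{aim}) gives
$X'X^{-1}=1+Z+O(e^{-m-n})$. We also have $UX^{-1}=1+Z+O(e^{-2m})$.
Therefore $\Vert U-X'\Vert=O(e^{-m-n})$, and this is at most
$e^{-m-n/2}$ if $n_0$ is large enough.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}] In part (a) we can assume
that $U\in SU(16)$ and $N>n_0$. Let
$D=\lceil\exp\sqrt{\log N}\,\rceil$. For $n\ge n_0$, apply Lemma
\ref{correction} at the $2D-2$ values $m=n,\,3n/2,\,..,\,Dn-n/2$. This
yields
\begin{equation}\label{recurrence}
L(Dn)\le120D\,L(n)+60C_1D^2n\log^4(Dn).
\end{equation}
Set $n_j=n_0D^j$, and let $J$ be the least index with $n_J\ge N$. Then
$n_J\le DN$ and $J\le1+\sqrt{\log N}$. By (\ref{recurrence}), the
ratios $\lambda_j=L(n_j)/n_j$ satisfy
$$\lambda_{j+1}\le120\lambda_j+60C_1D\log^4(DN),\qquad 0\le j<J.$$
Hence $\lambda_J\le120^J\left(\lambda_0+C_1D\log^4(DN)\right)$, where
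$\lambda_0$ depends only on $\G$. It follows that
$$L(N)\le DN\lambda_J
=O\left(N\,D^2\,120^{\sqrt{\log N}}\log^4N\right).$$
Since $2+\log120<7$, this proves (a).

For (b), regard each of the $M$ factors as an operator on four of the
$q$ qubits, and apply (a) with $e^{-N}=\epsilon/M$. The error of the
product is at most the sum of the errors of the factors.

For (c), we read the proof of (a) as a recursive procedure. Accuracy
$e^{-n_0}$ is reached by Theorem \ref{SK}. A call at accuracy
$e^{-n_{j+1}}$ makes fewer than $60D$ calls at accuracy $e^{-n_j}$, and
the lengths of the outputs obey (\ref{recurrence}). In all there are
$O((60D)^J)=N^{1+o(1)}$ calls.

Each correction requires the circuit of Proposition \ref{steps}, whose
construction takes time polynomial in $m$. It also requires the
matrices of $X$ and $Y$, their logarithms $Z=\log(UX^{-1})$ and
$\theta H=\log Y$, and the $g_j$. The two logarithms are taken at
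unitary matrices with spectrum bounded away from $-1$. The identity
(\ref{aim}) is only needed up to an error $O(e^{-m-n})$. To find the
$g_j$ it therefore suffices to conjugate $Z/\theta$ and $H$ to within
$O(e^{-n})$ of diagonal form, and then use the formulas in Lemma
\ref{thirty}. Jacobi's method does this with $O(n)$ plane rotations,
whatever the spacing of the eigenvalues, since each rotation reduces
the off-diagonal Hilbert--Schmidt norm by a fixed factor. All of these
calculations involve matrices of size at most $16$ and a number of
binary digits polynomial in $N$. This proves (c).
\end{proof}

\section{Fewer Qubits, and a Conjectural Sharp Bound}\label{questions}

Our proof uses exact inverses, and four qubits any two of which can
interact. A target on fewer qubits is covered if the missing qubits can
be borrowed. Their state is arbitrary, and it is restored to within the
error of the approximation. We prove nothing about circuits confined to
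one, two or three qubits, or about arbitrary dense subgroups of $SU(d)$.
Gate sets consisting only of gates on three or more qubits are also not
covered, because the reduction of $Q$ to the single parameter $\kappa$
is special to two-qubit gates.

The factor $\exp(7\sqrt{\log N})$ in Theorem \ref{main} comes from the
recursion (\ref{recurrence}); Proposition \ref{steps} loses only a
power of a logarithm. By \cite{HRC}, the spectral gap conjecture for
dense subgroups (see Section 2.2 of \cite{Ku}) would remove this
factor. Thus one expects the following, which we have not proved.

\begin{conjecture} For every universal gate set, $L(N)=O(N)$.
\end{conjecture}

\end{document}
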